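\documentclass[leqno,english]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\DD{{\mathbb D}}
\def\H{{\mathcal H}}
\def\O{{\mathcal O}}
\def\D{{\mathcal D}}
\def\Q{{\mathcal Q}}
\def\dis{{\mathfrak d}}
\def\<{\langle}
\def\>{\rangle}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\si{{\sigma}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\DIV}{div}
\numberwithin{equation}{section}

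\begin{document}

\title[Time of validity of WKB analysis]{The time of validity of WKB
analysis for generalized derivative nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semi-classical limit of generalized derivative nonlinear
Schr\"odinger equations with analytic data, in any dimension. We justify
the WKB expansion, with an exponentially small error, as long as the limit
solution is holomorphic in a strip that shrinks faster than the imaginary
parts of the characteristic speeds on its boundary. For weakly hyperbolic
solutions this covers the whole analytic lifespan. The rate is optimal:
for the focusing cubic equation we construct analytic data for which
convergence fails arbitrarily soon after the predicted time, although the
limit solution remains analytic. In the periodic case the limit solution
is global, which disproves the convergence part of a conjecture of
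Dubrovin, Grava, Klein and Moro.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting}

Let $\E$ be $\R$ or $\T=\R/2\pi\Z$, and let $d\ge1$. We study, as
$\eps\to0$, the solutions on $[0,T]\times\E^d$ of
\begin{equation}\label{eq:nls}
 i\eps\d_tu^\eps+\frac{\eps^2}{2}\Delta_Hu^\eps
 +i\frac\eps2\beta\cdot\nabla\big(g(|u^\eps|^2)u^\eps\big)
 -f(|u^\eps|^2)u^\eps=0,\qquad
 u^\eps_{\mid t=0}=a_0^\eps e^{i\phi_0^\eps/\eps}.
\end{equation}
Here $\beta\in\R^d$, $H$ is a real symmetric matrix,
$h(\xi)=\xi\cdot H\xi$ and $\Delta_H=h(\nabla)$. The functions $f,g$ are
entire, real on $\R$, and vanish at $0$. The phase $\phi_0^\eps$ is real
and the amplitude $a_0^\eps$ is complex. The equation studied by Carles
and Gallo in \cite{CG1} corresponds to $\E^d=\R$, $H=\beta=1$ and
polynomial $f,g$. They describe $u^\eps$ for a short time, and our
question is how long this description lasts.

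\subsection{Formal limit: characteristic speeds}

As in Grenier's work \cite{Grenier}, we obtain a solution
$u^\eps=a^\eps e^{i\phi^\eps/\eps}$ of \eqref{eq:nls} by solving
\begin{equation}\label{eq:grenier}
\left\{
\begin{aligned}
 &\d_t\phi^\eps+\tfrac12h(\nabla\phi^\eps)
 +\tfrac12g(|a^\eps|^2)\beta\cdot\nabla\phi^\eps+f(|a^\eps|^2)=0,\\
 &\d_ta^\eps+H\nabla\phi^\eps\cdot\nabla a^\eps
 +\tfrac12a^\eps\Delta_H\phi^\eps
 +\tfrac12\beta\cdot\nabla\big(g(|a^\eps|^2)a^\eps\big)
 =\tfrac{i\eps}2\Delta_Ha^\eps,
\end{aligned}
\right.
\end{equation}
with data $(\phi_0^\eps,a_0^\eps)$. The \emph{limit system} is
\eqref{eq:grenier} with $\eps=0$. We denote its solution by $(\phi,a)$ and
its data by $(\phi_0,a_0)$. With $v=\nabla\phi$ and $\rho=|a|^2$, its
characteristic speeds in a direction $\omega\in S^{d-1}$ are
\begin{equation}\label{eq:speeds}
 \mu_0=\big(Hv+\tfrac12g(\rho)\beta\big)\cdot\omega,\qquad
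 \mu_\pm=\mu_0+\gamma\rho\pm\sqrt\dis,
\end{equation}
where
\[
 \gamma=\tfrac12g'(\rho)\beta\cdot\omega,\qquad
 \mathsf k=f'(\rho)+\tfrac12g'(\rho)\beta\cdot v,\qquad
 \dis=\gamma^2\rho^2+h(\omega)\mathsf k\rho .
\]
In general $\dis$ has no sign. For the focusing cubic equation
\begin{equation}\label{eq:foc}
 i\eps\d_tu^\eps+\frac{\eps^2}2\d_x^2u^\eps+|u^\eps|^2u^\eps=0,
\end{equation}
we have $\dis=-\rho$, and the system for $(\rho,v)$ is elliptic.

\subsection{Rigorous limit: earlier work and functional setting}

In Sobolev spaces, the limit is justified in
\cite{Grenier,AC,CR} for defocusing nonlinearities with $g=0$, and in
\cite{DLT,DL} for $g\ne0$ under a strict sign condition on the solution
that implies hyperbolicity. When $\dis$ takes negative values, the limit
system is ill-posed in these spaces \cite{Metivier,LNT}.

For analytic data no sign is needed. G\'erard \cite{Gerard} and Thomann
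\cite{Thomann} treated $g=0$ with an exponentially small error. Carles and
Gallo \cite{CG1} treated $g\neq0$ up to the first corrector. They extended
their result in \cite{CG2} to $\E^d$ and to any $H$, and also to
potentials and nonlocal terms, which we leave aside. See \cite{Ferriere}
for the logarithmic equation and \cite{DS,BKS} for modulated plane waves.
These theorems hold on a short time interval of Cauchy--Kovalevskaya type.
In \cite{CG1,CG2} it is shorter than $w_0/M$, where $w_0$ is the initial
radius of analyticity and $M$ is a large constant depending on the norms
of the data and on the regularity index.

Longer times have been reached by inverse scattering, for \eqref{eq:foc}
with special families of data \cite{KMM,TVZ}. Dubrovin, Grava, Klein and
Moro \cite[Main Conjecture, Part~2]{DGKM} conjectured, for a class of
systems containing \eqref{eq:foc}, that density and velocity converge
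locally uniformly until the first singularity of the limit solution,
provided their initial values are analytic and independent of $\eps$. The
periodic case is among those they list. The computations of Clarke and
Miller \cite{CM} show, however, that the limit is sensitive to the complex
singularities of the data.

We use the spaces of \cite{GV,CG1}. For $w\ge0$ and $\ell\in\R$, the norm
of $\H_w^\ell$ is given by
\[
 \|\psi\|_{\H_w^\ell}^2=\int\<\xi\>^{2\ell}e^{2w\<\xi\>}
 |\hat\psi(\xi)|^2d\xi,\qquad \<\xi\>=\sqrt{1+|\xi|^2},
\]
with a sum over $\Z^d$ if $\E=\T$. When $w$ depends on $t$, we write
$\psi\in C([0,T],\H_w^\ell)$ if $e^{w\<D\>}\psi\in C([0,T],H^\ell)$, and
we define $L^2_T\H_w^\ell$ in the same way. The spaces
\[
 Y_w^\ell=C([0,T],\H_w^\ell)\cap L_T^2\H_w^{\ell+1/2},\qquad
 X_w^\ell=Y_w^{\ell+1}\times Y_w^\ell
\]
carry the sum of the natural norms. For $\ell>d/2$, $\H_w^\ell$ is an
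algebra, with a constant independent of $w$ (see \cite{GV} and
\cite[Proposition~2.1]{CG2}). Moreover,
\begin{equation}\label{eq:evol}
 \frac d{dt}\|\psi\|_{\H_w^\ell}^2
 =2\RE\<\psi,\d_t\psi\>_{\H_w^\ell}+2\dot w\|\psi\|^2_{\H_w^{\ell+1/2}}.
\end{equation}

Let $(\phi,a)\in C([0,T],\H_w^{\ell+1}\times\H_w^\ell)$, with $\ell>d/2$
and $w$ continuous. Then $v,a,\bar a$ and $\rho$ extend holomorphically in
space, and the extensions are bounded and uniformly continuous on
$\{(t,z):|\IM z|\le w(t)\}$. So \eqref{eq:speeds} makes sense at complex
points. For $0\le y\le w(t)$ we set
\begin{equation}\label{eq:Lambda}
 \Lambda(t,y)=\sup_{x\in\E^d,\ \omega\in S^{d-1}}\
 \max_{j\in\{0,+,-\}}\big(-\IM\mu_j(t,x+iy\omega,\omega)\big)_+ .
\end{equation}
This is the largest speed at which a complex characteristic enters the
strip $|\IM z|<y$. The function $\Lambda$ is continuous, by continuity of
the roots of a monic polynomial.

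\subsection{Main results}

Our hypothesis involves the limit solution only. Neither this solution nor
$T$ has to be small.

\begin{assumption}\label{hyp}
We have $\ell>(d+1)/2$, the function $w\in C^1([0,T])$ is positive,
$(\phi,a)\in C([0,T],\H_w^{\ell+1}\times\H_w^\ell)$ solves the limit
system, and
\begin{equation}\label{eq:adm}
 \dot w(t)+\Lambda(t,w(t))<0\qquad\text{for all }t\in[0,T].
\end{equation}
\end{assumption}

Write $\|\cdot\|_{\rm in}$ for the norm of
$\H_{w(0)}^{\ell+1}\times\H_{w(0)}^\ell$, and let
$r_0^\eps=\|(\phi_0^\eps-\phi_0,a_0^\eps-a_0)\|_{\rm in}$. We begin with
existence and convergence on all of $[0,T]$.

\begin{theorem}\label{th:wp}
Suppose that Assumption~\ref{hyp} holds, and let $0<\si<w(T)$. There are
$\eps_0,C>0$ such that, if $0\le\eps\le\eps_0$ and $r_0^\eps\le\eps_0$,
then \eqref{eq:grenier} has a unique solution in $X_{w-\si}^\ell$, and
\[
 \|(\phi^\eps-\phi,a^\eps-a)\|_{X_{w-\si}^\ell}\le C(r_0^\eps+\eps).
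\]
\end{theorem}

The full expansion holds on the same interval. Fix $p\ge0$ and pairs
$(\phi_{n0},a_{n0})$, $1\le n\le p$, with finite norm $\|\cdot\|_{\rm in}$
and $\phi_{n0}$ real. Set these pairs equal to $0$ for $n>p$, and let
\[
 r_p^\eps=\Big\|(\phi_0^\eps-\phi_0,a_0^\eps-a_0)
 -\sum_{n=1}^p\eps^n(\phi_{n0},a_{n0})\Big\|_{\rm in}.
\]

\begin{theorem}\label{th:all}
Suppose that Assumption~\ref{hyp} holds, and let $0<\si<w(T)$. Then
\eqref{eq:grenier} has a formal solution
$(\phi,a)+\sum_{n\ge1}\eps^n(\phi_n,a_n)$, whose coefficients lie in
$X_{w-\si}^\ell$ and have initial values $(\phi_{n0},a_{n0})$. There are
$\eps_0,C>0$ such that, if $0<\eps\le\eps_0$ and $r_p^\eps\le\eps_0$, then
for every $N\ge1$,
\begin{equation}\label{eq:gevrey}
 \Big\|(\phi^\eps-\phi,a^\eps-a)-\sum_{1\le n<N}\eps^n(\phi_n,a_n)
 \Big\|_{X_{w-\si}^\ell}\le Cr_p^\eps+C^{N+1}N!\,\eps^N .
\end{equation}
\end{theorem}

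Let $j^\eps=\IM(\eps\bar u^\eps\nabla u^\eps)$. Let $u_N^\eps$ be the WKB
state whose phase and amplitude are the above series, truncated to $n<N$.

\begin{corollary}\label{cor:wf}
Under the assumptions of Theorem~\ref{th:all}, uniformly on $[0,T]$,
\begin{align*}
 \big\||u^\eps|^2-\rho\big\|_{L^1\cap L^\infty}
 +\|j^\eps-\rho v\|_{L^1\cap L^\infty}&=\O(r_0^\eps+\eps),\\
 \|u^\eps-ae^{i\phi_1}e^{i\phi/\eps}\|_{L^2\cap L^\infty}
 &=\O(r_p^\eps/\eps+\eps).
\end{align*}
Moreover, there is $c>0$ such that for $N=\lfloor2c/\eps\rfloor$,
\[
 \|u^\eps-u_N^\eps\|_{L^2\cap L^\infty}=\O(r_p^\eps/\eps+e^{-c/\eps}).
\]
\end{corollary}

Theorem~1.1 of \cite{CG1} gives a limit solution with $w=w_0-Mt$ and with
bounds independent of $M$. Hence \eqref{eq:adm} holds for $M$ large. The
cases $(p,N)=(0,1)$ and $(1,2)$ of \eqref{eq:gevrey} are then the error
estimates of \cite{CG1}, for small $\eps$ and up to the arbitrarily small
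loss $\si$. The gain in time is largest when the speeds are real on the
real domain.

\begin{corollary}\label{cor:hyp}
Let $\ell>(d+1)/2$.
\begin{enumerate}
\item Let $(\phi,a)\in C([0,T],\H_{w_0}^{\ell+1}\times\H_{w_0}^\ell)$
solve the limit system, for some constant $w_0>0$. If $\dis\ge0$ on
$[0,T]\times\E^d\times S^{d-1}$, then Assumption~\ref{hyp} holds on
$[0,T]$, with $w=\frac12w_0e^{-Mt}$ and $M$ large.
\item Let $f=0$, $\phi_0=0$ and $a_0\in\H_{w_0}^\ell$. Put
$G(s)=\frac12g(s)+sg'(s)$, and let
\[
 T_*=\Big(\sup_x\big(-\beta\cdot\nabla[G(|a_0|^2)]\big)\Big)^{-1}
 \in(0,\infty]
\]
be the shock time of $\d_t\rho+G(\rho)\beta\cdot\nabla\rho=0$. For every
$T<T_*$, Assumption~\ref{hyp} holds for some $w$.
\end{enumerate}
\end{corollary}

No symmetrizer is required in (1), and the speeds may cross in any manner.
The data in (2) violate the sign condition of \cite{DLT}.

Our last result shows that analyticity of the limit solution does not
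suffice, and that the rate in \eqref{eq:adm} is the right one.

\begin{theorem}\label{th:sharp}
Consider \eqref{eq:foc} on $\E=\T$ or $\R$. Let $w_0>0$, $0<\delta<1$,
$T=(1+\delta)w_0$ and $T_1>T$. There are data $(\phi_0,a_0)$, independent
of $\eps$, and a compact set $\Omega\subset[0,T]\times\E$ such that:
\begin{enumerate}
\item The limit system has a solution in
$C([0,T_1],\H_{w_0}^3\times\H_{w_0}^2)$, and $\Lambda\le1+\delta$ on
$[0,T_1]\times[0,w_0]$. In particular, Corollary~\ref{cor:wf} applies on
$[0,T']$ for all $T'<w_0/(1+\delta)$.
\item For every continuous real function $\phi_1$,
\begin{align}
 \limsup_{\eps\to0}\Big(\big\||u^\eps|^2-\rho\big\|_{L^\infty(\Omega)}
 +\|j^\eps-\rho v\|_{L^\infty(\Omega)}\Big)&>0,\label{eq:fail1}\\
 \limsup_{\eps\to0}
 \|u^\eps-ae^{i\phi_1}e^{i\phi/\eps}\|_{L^\infty(\Omega)}&>0.
 \label{eq:fail2}
\end{align}
\end{enumerate}
If $\E=\R$, we can take $\phi_0=0$. If $\E=\T$, we can take $a_0>0$, with
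{\rm(1)} valid for all $T_1$, and with $(v,a)\to(0,1)$ exponentially fast
as $t\to+\infty$.
\end{theorem}

Consequently, $\Lambda$ cannot be replaced by $\theta\Lambda$ in
\eqref{eq:adm} for any $\theta\in(0,1)$: take $\delta$ small and
$w=w_0-Mt$ with $\theta(1+\delta)<M<1/(1+\delta)$. The periodic example
has analytic initial density and velocity, independent of $\eps$, and no
singularity forms for $t\ge0$. It is therefore a counterexample to
\cite[Main Conjecture, Part~2]{DGKM}.

\begin{remark}
We do not claim that \eqref{eq:adm} is necessary for each individual
solution. The example on $\R$ has a complex amplitude, so it lies outside
the scope of \cite{DGKM}. Neither example contradicts Part~3 of that
conjecture, which concerns generic data near a singularity.
\end{remark}

The positive results rest on one observation: in \eqref{eq:grenier},
dispersion replaces $\dis$ by $\dis+s^2$ with $s$ real, and this never
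increases $|\IM\sqrt\dis|$, even for complex $\dis$. Conditions on the
boundary of a complex domain, in the spirit of \eqref{eq:adm}, are
classical for linear holomorphic equations \cite{Zerner,BS}. Lyapunov
functions of stable matrices are used for weakly hyperbolic systems in
\cite{CNR}, and frequency truncation is a known source of exponential
estimates (see e.g. \cite{Matthies}). Theorem~\ref{th:sharp} combines the
Lax pair of \cite{ZS} with Baire's theorem. The link between small
spectral gaps and the time at which modulational instability appears is
familiar from finite-gap theory \cite{GS}.

\section{Well-posedness}\label{sec:wp}

We treat $b=\bar a$ as an independent unknown. For
$W=(v,a,b)\in\C^{d+2}$, put $\rho=ab$ and
$E(W)=\frac12h(v)+\frac12g(\rho)\beta\cdot v+f(\rho)$. Consider
\begin{equation}\label{eq:W}
 \d_tW+A(W,\nabla)W=\eps\D W,\qquad
 \D=\tfrac i2J\Delta_H,\quad J=\diag(0,\dots,0,1,-1),
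\end{equation}
where $A(W,\xi)=\sum_j\xi_jA_j(W)$ is defined by
\[
 A(W,\nabla)W=\begin{pmatrix}
 \nabla E(W)\\
 Hv\cdot\nabla a+\frac12a\DIV(Hv)+\frac12\beta\cdot\nabla(g(\rho)a)\\[2pt]
 Hv\cdot\nabla b+\frac12b\DIV(Hv)+\frac12\beta\cdot\nabla(g(\rho)b)
 \end{pmatrix}.
\]
The $A_j$ are entire and vanish at $0$. The function
$W^0=(\nabla\phi,a,\bar a)$ solves \eqref{eq:W} with $\eps=0$.

\begin{lemma}\label{lem:eig}
For $W\in\C^{d+2}$, $\omega\in S^{d-1}$ and $s\in\R$, every eigenvalue
$\mu$ of $A(W,\omega)+sJ$ satisfies
$-\IM\mu\le\max_{j\in\{0,+,-\}}(-\IM\mu_j)_+$.
\end{lemma}

\begin{proof}
The range of the matrix lies in $\C\omega\times\C^2$. On this space it
acts as
\[
 \mu_0+\begin{pmatrix}
 0&\mathsf kb&\mathsf ka\\
 h(\omega)a/2&\gamma\rho+s&\gamma a^2\\
 h(\omega)b/2&\gamma b^2&\gamma\rho-s
 \end{pmatrix}.
\]
The characteristic polynomial of the last matrix is
$X\big((X-\gamma\rho)^2-\dis-s^2\big)$. So $\mu$ is one of $0$, $\mu_0$
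and $\mu_0+\gamma\rho\pm\sqrt{\dis+s^2}$. The identity
\begin{equation}\label{eq:sqrt}
 2(\IM\sqrt z)^2=|z|-\RE z
\end{equation}
and the triangle inequality give $|\IM\sqrt{\dis+s^2}|\le|\IM\sqrt\dis|$.
\end{proof}

The linearization of \eqref{eq:W} at $W^0$ is
\[
 L_\eps U=\d_tU+A(W^0,\nabla)U+A_0U-\eps\D U,\qquad
 A_0U=\sum_j\big(A_j'(W^0)U\big)\d_jW^0 .
\]

\begin{proposition}\label{prop:lin}
Suppose that Assumption~\ref{hyp} holds and that
$W^0\in C([0,T],\H_w^m)$ for all $m$. There are $\eps_0,C>0$ such that for
$0\le\eps\le\eps_0$, $F\in L^2_T\H_w^{\ell-1/2}$ and
$U_0\in\H_{w(0)}^\ell$, the problem $L_\eps U=F$, $U(0)=U_0$ has a unique
solution in $Y_w^\ell$, and
\begin{equation}\label{eq:lin}
 \|U\|_{Y_w^\ell}\le C\big(\|U_0\|_{\H_{w(0)}^\ell}
 +\|F\|_{L_T^2\H_w^{\ell-1/2}}\big).
\end{equation}
\end{proposition}

\begin{proof}
We first prove \eqref{eq:lin} as an a priori estimate for
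$L_\eps+M\<D\>$, uniformly in $M\ge0$. We work with the traces
$U(t,x+iw(t)\omega)$, whose Fourier transforms are
$e^{-w\xi\cdot\omega}\hat U$. Let $q=(d-1)/4$. Since $w$ stays in a
compact subset of $(0,\infty)$, we have
$\int_{S^{d-1}}e^{-2w\xi\cdot\omega}d\omega\asymp
\<\xi\>^{-2q}e^{2w\<\xi\>}$, with the counting measure if $d=1$. Hence
\begin{equation}\label{eq:trace}
 \int_{S^{d-1}}\|\psi(\cdot+iw\omega)\|_{H^s}^2d\omega
 \asymp\|\psi\|_{\H_w^{s-q}}^2 .
\end{equation}

\smallbreak\noindent{\bf First step: frozen coefficients.}
For $0<\theta<1/2$ and $K>0$, put
$n_\omega(\xi)=(\xi\cdot\omega+(1-\theta)|\xi|)_+$ and
\[
 P_\omega(t,x,\xi)=iA\big(W^0(t,x+iw\omega),\xi\big)+\dot w\,\omega\cdot\xi
 +\tfrac{i\eps}2h(\xi)J+M\<\xi\>+Kn_\omega(\xi).
\]
We claim that $\theta$ and $K$ can be chosen so that
\begin{equation}\label{eq:semigroup}
 |e^{-\tau P_\omega(t,x,\xi)}|\le Ce^{-c\tau|\xi|},\qquad\tau\ge0,
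\end{equation}
with $C,c>0$ independent of $t,x,\xi,\omega,\eps,M$.

Let $B=\dot w+i(A(W^0(t,x+iw\omega),\omega)+sJ)$, with $s\in\R$. By
Lemma~\ref{lem:eig} and \eqref{eq:adm}, the eigenvalues of $B$ have real
part at most $-3c$, for a uniform $c>0$. Put $B$ in upper triangular form
in an orthonormal basis. The entries above the diagonal are also entries
of $B+B^*$, which is bounded independently of $s$. Conjugating by
$\diag(1,\varsigma,\varsigma^2,\dots)$, with $\varsigma$ small and fixed,
we find $S$ such that $|S|+|S^{-1}|\le C$ and the Hermitian part of
$S^{-1}BS$ is at most $-2c$.

If $\xi\ne0$ and $\xi\cdot\omega\le-(1-2\theta)|\xi|$, then
$|\xi/|\xi|+\omega|\le2\sqrt\theta$. With $s=-\eps h(\xi)/(2|\xi|)$, the
matrix $P_\omega/|\xi|$ is the sum of $-B+\O(\sqrt\theta)$ and of a
nonnegative scalar. This gives \eqref{eq:semigroup} for $\theta$ small.
For the other $\xi$ we have $n_\omega(\xi)\ge\theta|\xi|$, so the
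Hermitian part of $P_\omega$ is at least $c|\xi|$ for $K$ large. The claim
follows.

Let $I=[t_0,t_1]\subset[0,T]$ and $P^y=P_\omega(t_0,y,D)$. Write
$\|\cdot\|$ for the norm of $L^2(I\times\E^d)$. Duhamel's formula at each
frequency, \eqref{eq:semigroup} and Young's inequality in time give
\begin{equation}\label{eq:frozen}
 \|\nabla Z\|\le C\big(\|Z(t_0)\|_{H^{1/2}}+\|(\d_t+P^y)Z\|\big).
\end{equation}

\smallbreak\noindent{\bf Second step: localization.}
Let $U\in Y_w^{1/2-q}$ satisfy
$(L_\eps-A_0+M\<D\>)U=F\in L^2_T\H_w^{-q}$. Let $V$ and $F_\omega$ be the
traces of $U$ and $F$. By \eqref{eq:trace}, for almost every $\omega$ we
have $V\in L^2_TH^1$, $V(t_0)\in H^{1/2}$ and $F_\omega\in L^2_TL^2$.
Moreover,
\[
 \d_tV+P_\omega(t,x,D)V=F_\omega+Kn_\omega(D)V .
\]
Take a smooth $\chi$, supported in $|x|\le\varrho$, with
$\|\chi\|_{L^2}=1$. Put $\chi_y=\chi(\cdot-y)$, and assume
$|I|\le\varrho$. Then
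\[
 (\d_t+P^y)(\chi_yV)=\chi_y\big(F_\omega+Kn_\omega(D)V\big)
 +\chi_y\big(P^y-P_\omega(t,x,D)\big)V+[P^y,\chi_y]V .
\]
We estimate the right side in $L^2(dt\,dx\,dy)$. By uniform continuity of
$W^0$ and $\dot w$, the second term is $o(1)\|\nabla V\|$ as
$\varrho\to0$. For a Fourier multiplier $p(D)$, Plancherel's theorem in
$x$ and $y$ gives
\[
 \int\|[p(D),\chi_y]\psi\|_{L^2}^2dy
 \le C\iint|\hat\chi(\xi-\xi')|^2|p(\xi)-p(\xi')|^2
 |\hat\psi(\xi')|^2d\xi\,d\xi'.
\]
The symbols $n_\omega$ and $\<\xi\>$ are Lipschitz, and the commutators
with the differential part of $P^y$ are explicit. So the third term is at
most $C_\varrho((1+M)\|V\|+\eps\|\nabla V\|)$. The same formula gives
$\int\|\chi_yV(t_0)\|_{H^{1/2}}^2dy\le C_\varrho\|V(t_0)\|_{H^{1/2}}^2$.
Finally,
$\|\nabla V\|\le\|\nabla(\chi_yV)\|_{L^2(dt\,dx\,dy)}+C_\varrho\|V\|$.

Apply \eqref{eq:frozen} to $Z=\chi_yV$ and take the $L^2$ norm in $y$.
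Choosing first $\varrho$ and then $\eps_0$ small, we obtain
\[
 \|\nabla V\|\le C\big(\|V(t_0)\|_{H^{1/2}}+\|F_\omega\|+(1+M)\|V\|
 +\|n_\omega(D)V\|\big).
\]
On the support of $n_\omega$ we have
$e^{-w\xi\cdot\omega}\le e^{(1-\theta)w|\xi|}$. Since $\min w>0$, the last
term is at most $C\|U\|_{L_I^2\H_w^{-q}}$. Integration in $\omega$ yields,
for $s=-q$,
\begin{equation}\label{eq:maxreg}
 \|U\|_{L_I^2\H_w^{s+1}}\le C\big(\|U(t_0)\|_{\H_{w(t_0)}^{s+1/2}}
 +\|F\|_{L_I^2\H_w^s}+(1+M)\|U\|_{L_I^2\H_w^s}\big).
\end{equation}

\smallbreak\noindent{\bf Third step: the a priori estimate.}
The entries of $A_j(W^0)$ and $A_0$ lie in $C([0,T],\H_w^m)$ for all $m$.
We use $\<\xi\>\le\<\xi-\xi'\>+\<\xi'\>$ and the inequalities of Peetre
and Young. They show that these matrices act boundedly on every $\H_w^s$,
and that $[\<D\>^m,A_j(W^0)]$ maps $\H_w^{s+m-1}$ to $\H_w^s$.

Now let $U\in Y_w^\ell$ solve $(L_\eps+M\<D\>)U=F$. The second step,
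applied to $\<D\>^{\ell+q-1/2}U$, gives \eqref{eq:maxreg} with
$s=\ell-1/2$. Since $\D$ is skew-adjoint, \eqref{eq:evol} applied to
$e^{-\eps t\D}U$ gives
\[
 \sup_I\|U\|^2_{\H_w^\ell}+M\|U\|^2_{L_I^2\H_w^{\ell+1/2}}
 \le C\big(\|U(t_0)\|^2_{\H_{w(t_0)}^\ell}
 +\|U\|^2_{L_I^2\H_w^{\ell+1/2}}+\|F\|^2_{L_I^2\H_w^{\ell-1/2}}\big).
\]
For $M\ge2C$ this alone proves \eqref{eq:lin} on $I$. For $M\le2C$ we
insert \eqref{eq:maxreg}. Its last term is at most
$C'|I|^{1/2}\sup_I\|U\|_{\H_w^\ell}$, and it is absorbed if $|I|$ is below
a fixed constant. Finitely many such intervals cover $[0,T]$, whence
\eqref{eq:lin} and uniqueness.

\smallbreak\noindent{\bf Fourth step: existence.}
The Cauchy problem for $\d_t-\eps\D+M\<D\>$ is solved in $Y_w^\ell$ by
Fourier transform. For zero data, the solution operator has norm at most
$1/M$ from $L_T^2\H_w^{\ell-1/2}$ to $L_T^2\H_w^{\ell+1/2}$. A Neumann
series therefore solves the problem for $L_\eps+M\<D\>$ when $M$ is large.
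As \eqref{eq:lin} is uniform in $M$, another Neumann series allows us to
decrease $M$ by a fixed amount. We reach $M=0$ in finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:wp}]
For existence we may take $\si$ small. By continuity of $\Lambda$, the
weights $w_1=w-\si/2$ and $w_2=w-\si$ then satisfy \eqref{eq:adm}, and
Proposition~\ref{prop:lin} applies to both. Put $Y_j=Y_{w_j}^\ell$ and
$Z_j=L_T^2\H_{w_j}^{\ell-1/2}$.

Since $\H_{w_j}^{\ell-1/2}$ is an algebra, $W\mapsto A(W,\nabla)W$ is
holomorphic from $Y_j$ to $Z_j$, and bounded on bounded sets. With
$W=W^0+U$, equation \eqref{eq:W} becomes
\begin{equation}\label{eq:U}
 L_\eps U=\eps\D W^0-\Q(U),
\end{equation}
where $\Q$ is holomorphic, $\Q(0)=0$, and on the unit ball of $Y_j$,
\begin{equation}\label{eq:Q}
 \|\Q(U)-\Q(U')\|_{Z_j}\le
 C\big(\|U\|_{Y_j}+\|U'\|_{Y_j}\big)\|U-U'\|_{Y_j}.
\end{equation}
Fix $r_*>0$ so small that, for $j=1,2$, the Lipschitz constant of $\Q$ on
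the ball of radius $r_*$, multiplied by the constant in \eqref{eq:lin}, is
at most $1/4$. For $\eps+r_0^\eps$ small, the contraction principle gives
a unique solution $U^\eps$ of \eqref{eq:U} in this ball of $Y_2$, with
$W^0(0)+U^\eps(0)=(\nabla\phi_0^\eps,a_0^\eps,\overline{a_0^\eps})$. It
satisfies $\|U^\eps\|_{Y_2}\le C(r_0^\eps+\eps)$.

Write $W^\eps=W^0+U^\eps=(v^\eps,a^\eps,b^\eps)$. The map
$(v,a,b)\mapsto(\bar v,\bar b,\bar a)$ preserves the equation, the data
and the ball. Hence $v^\eps$ is real and $b^\eps=\overline{a^\eps}$. Set
\begin{equation}\label{eq:phase}
 \phi^\eps(t)=\phi_0^\eps-\int_0^tE(W^\eps(t'))\,dt' .
\end{equation}
The first equation in \eqref{eq:W} gives $\nabla\phi^\eps=v^\eps$, and
\eqref{eq:phase} bounds $\phi^\eps-\phi$ in $C([0,T],L^2)$. So
$(\phi^\eps,a^\eps)$ solves \eqref{eq:grenier} and satisfies the stated
estimate.

For uniqueness we argue as in \cite{CG1}. Suppose that two solutions in
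$X_{w-\si}^\ell$ agree at $t_0$, and let $U$ be the difference of the
corresponding $W$. Both are bounded in every $\H_{w_*}^m$, where
$w_*=(w(T)-\si)/2$. With $\tilde w=w_*-M(t-t_0)$, \eqref{eq:evol} gives
$\frac d{dt}\|U\|_{\H_{\tilde w}^\ell}^2\le
(C-2M)\|U\|_{\H_{\tilde w}^{\ell+1/2}}^2$, where $C$ does not depend on
$M$ or $t_0$. Thus $U$ vanishes on an interval of fixed length after
$t_0$, and then on $[0,T]$.
\end{proof}

\section{Approximation at any order}

\begin{proof}[Proof of Theorem~\ref{th:all}]
We keep the notation of the previous proof. Let $\Pi_k$ be the projection
on the frequencies $|\xi|\le k$. For $k\ge1$,
\begin{equation}\label{eq:Pi}
 \|\D\Pi_k\|_{Y_j\to Z_j}\le Ck,\qquad
 \|\D(1-\Pi_k)\|_{Y_1\to Z_2}\le Ce^{-\si k/4}.
\end{equation}
After truncation, the small parameter can be taken complex. Consider
\begin{equation}\label{eq:trunc}
 L_0U^k=\zeta\D\Pi_k(W^0+U^k)-\Q(U^k),\qquad
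 U^k(0)=\sum_{n=1}^p\zeta^n(\nabla\phi_{n0},a_{n0},\overline{a_{n0}}).
\end{equation}
By \eqref{eq:lin}, \eqref{eq:Q} and \eqref{eq:Pi}, there is $c>0$,
independent of $k$, such that for $|\zeta|<c/k$ this problem is solved by
contraction in the ball of radius $r_*$ of $Y_1$. The iterates converge
uniformly, so $U^k$ is holomorphic in $\zeta$.

For $k\ge2$, the difference $U'=U^k-U^{k-1}$ vanishes at $t=0$, and
\[
 L_0U'=\zeta\D\Pi_kU'+\zeta\D(\Pi_k-\Pi_{k-1})(W^0+U^{k-1})
 -\Q(U^k)+\Q(U^{k-1}).
\]
Decreasing $c$ if necessary, we get $\|U'\|_{Y_2}\le Ce^{-\si k/4}$. For
$\zeta=\eps<c/k$, we can also write \eqref{eq:trunc} as
\[
 L_\eps U^k=\eps\D W^0-\Q(U^k)-\eps\D(1-\Pi_k)(W^0+U^k).
\]
Comparison with \eqref{eq:U} gives
$\|U^\eps-U^k\|_{Y_2}\le C(r_p^\eps+e^{-\si k/4})$.

Let $a^k$ be the $a$-component of $W^0+U^k$. Define $\phi^k$ from
$W^0+U^k$ as in \eqref{eq:phase}, with initial value
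$\phi_0+\sum\zeta^n\phi_{n0}$. Put $\Phi^k(\zeta)=(\phi^k-\phi,a^k-a)$,
$\Phi^0=0$, and $D_k=\Phi^k-\Phi^{k-1}$. From now on the norm is that of
$X_{w-\si}^\ell$. We have shown that $\|D_k(\zeta)\|\le Ce^{-\si k/4}$ for
$|\zeta|<c/k$, and that, with $k_\eps=\lfloor c/(2\eps)\rfloor$,
\begin{equation}\label{eq:compare}
 \Big\|(\phi^\eps-\phi,a^\eps-a)-\sum_{k\le k_\eps}D_k(\eps)\Big\|
 \le C\big(r_p^\eps+e^{-\si k_\eps/4}\big).
\end{equation}

Expand $D_k=\sum_{n\ge1}\zeta^nD_{k,n}$. Cauchy's estimates give
$\|D_{k,n}\|\le Ce^{-\si k/4}(k/c)^n$, so we may define
$(\phi_n,a_n)=\sum_kD_{k,n}$. The Taylor coefficients of $U^k$ converge in
$Y_2$ for the same reason. They have the symmetry used in
Section~\ref{sec:wp}, because $U^k$ has it for real $\zeta$. Identifying
powers of $\zeta$ in \eqref{eq:trunc} and letting $k\to\infty$, we see
that the $(\phi_n,a_n)$ form a formal solution with the required data.

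For all $k,N\ge1$,
\[
 \Big\|\mathbf 1_{k\le k_\eps}D_k(\eps)-\sum_{n<N}\eps^nD_{k,n}\Big\|
 \le2Ce^{-\si k/4}\Big(\frac{2\eps k}c\Big)^N .
\]
Indeed, if $k\le k_\eps$, we sum the tail of a geometric series with ratio
$\eps k/c\le1/2$. If $k>k_\eps$, then $2\eps k/c>1$, so
$(\eps k/c)^n\le2^{-n}(2\eps k/c)^N$ for $n<N$. The right side for
$k=k_\eps+1$ also dominates the exponential in \eqref{eq:compare}, up to a
constant. Summing over $k$ and using $k^N\le N!(8/\si)^Ne^{\si k/8}$, we
obtain \eqref{eq:gevrey}.
\end{proof}

\section{Convergence of the wave function}

\begin{proof}[Proof of Corollary~\ref{cor:wf}]
Since $w(T)>\si$, the norm of $X_{w-\si}^\ell$ controls all Sobolev norms,
uniformly in time. We have $|u^\eps|=|a^\eps|$ and
$j^\eps=|a^\eps|^2\nabla\phi^\eps+\eps\IM(\overline{a^\eps}\nabla a^\eps)$,
so the first estimate follows from Theorem~\ref{th:wp}. For real $\psi$
and complex $b$,
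\[
 |a^\eps e^{i\phi^\eps/\eps}-be^{i\psi/\eps}|
 \le|a^\eps-b|+\eps^{-1}|a^\eps|\,|\phi^\eps-\psi| .
\]
Taking $(\psi,b)=(\phi+\eps\phi_1,a)$ and $N=2$ in \eqref{eq:gevrey} gives
the second estimate. For the third, take $2c=1/(eC)$, with $C$ as in
\eqref{eq:gevrey}. Then $C^NN!\,\eps^N\le(CN\eps)^N\le e^{-N}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
(1) All space derivatives of $v$ and $\rho$ are bounded for
$|\IM z|\le w_0/2$. Hence $\IM\mu_0$ and $\IM(\gamma\rho)$ are $\O(y)$ at
$x+iy\omega$, for $0\le y\le w_0/2$. On the real domain $\dis$ is
nonnegative with bounded Hessian, so $|\nabla\dis|^2\le C\dis$ (Glaeser's
inequality). Write
\[
 \dis(x+iy\omega)=z+\O(y^2),\qquad z=\dis(x)+iy\,\omega\cdot\nabla\dis(x).
\]
Either $z=0$, or $|z|-\RE z\le(\IM z)^2/(2\RE z)\le Cy^2$. The right side
of \eqref{eq:sqrt} is Lipschitz, so $|\IM\sqrt{\dis(x+iy\omega)}|\le Cy$.
Thus $\Lambda(t,y)\le Cy$, and any $M>C$ is suitable.

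(2) For $t\le T<T_*$, the map $X_t(x)=x+tG(|a_0(x)|^2)\beta$ is a
diffeomorphism with Jacobian at least $1-T/T_*$. Moreover, $X_t-{\rm id}$
is bounded and holomorphic in a fixed strip. By the inverse function
theorem, with uniform radii, $X_t^{-1}$ extends to a strip independent of
$t$. So $\rho=|a_0|^2\circ X_t^{-1}$ is bounded and holomorphic in such a
strip, and it solves $\d_t\rho+G(\rho)\beta\cdot\nabla\rho=0$.

We solve $\d_ta+\frac12\beta\cdot\nabla(g(\rho)a)=0$ by characteristics.
The field $g(\rho)\beta/2$ is real on $\E^d$ and Lipschitz in a strip. Its
flow therefore changes $|\IM z|$ by a bounded factor, and its Jacobian is
bounded above and below. Hence $a$ is holomorphic and square integrable in
a thinner strip, uniformly in $t$. The equation then gives
$a\in C([0,T],\H_{w'}^\ell)$ for some constant $w'>0$.

The functions $|a|^2$ and $\rho$ both solve
$\d_tn+\frac12g(\rho)\beta\cdot\nabla n+n\,\beta\cdot\nabla g(\rho)=0$
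with the same data, so they coincide. Thus $(0,a)$ solves the limit
system. Here $\mathsf k=0$ and $\dis=\gamma^2\rho^2\ge0$, so (1) applies.
\end{proof}

\section{Loss of convergence}

We now prove Theorem~\ref{th:sharp}. Recall that for fixed $\eps$,
\eqref{eq:foc} is globally well-posed in $H^s(\E)$ for every integer
$s\ge1$. We regard functions on $\T$ as periodic functions on $\R$.

The plan is as follows. If a solution stays close to a plane wave until
time $T$, then a Riccati equation built from its initial data has an
exponentially accurate solution. This property is destroyed by arbitrarily
small analytic perturbations of the data, so Baire's theorem applies.

\subsection{Parameters}

Fix $w_1\in(w_0,T)$ and $\nu\in(w_1/T,1)$. Put $\xi=2\sqrt{1-\nu^2}$, and
choose $\alpha,\alpha'$ and $\vartheta\in(2/5,1/2)$ with
\[
 w_1\xi<\alpha<\alpha'<\nu\xi T,\qquad \vartheta(\alpha+\alpha')>\alpha .
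\]
Set $\tau=e^{-\alpha/\eps}$, $\tau'=e^{-\alpha'/\eps}$, and
\[
 \lambda_0=i\nu,\qquad\kappa(\lambda)=\sqrt{1+\lambda^2},\qquad
 m_\pm(\lambda)=i(\lambda\pm\kappa).
\]
Then $\kappa(\lambda_0)=\xi/2$, $\kappa'(\lambda_0)\ne0$,
$|m_+(\lambda_0)|=1$ and $1+m_+^2=2i\lambda m_+$.

Let $\DD\subset\{|\lambda|<1,\ \IM\lambda>0\}$ be a closed disc, centered
at $\lambda_0$, on which $2T\IM(\lambda\kappa)>\alpha'$. On $\DD$,
$\IM\kappa$ has the sign of $\RE\lambda$. Choose closed arcs
$\Gamma_\pm\subset\d\DD\cap\{\pm\RE\lambda>0\}$, each of normalized length
$\vartheta$, and let $c_0=\min_{\Gamma_+\cup\Gamma_-}|\IM\kappa|>0$.
Finally, choose $b_0>0$ and $x_0\ge\pi$ such that
\[
 b_0w_1^2+w_1\xi<\alpha,\qquad c_0x_0\ge\alpha',\qquad b_0x_0^2\ge\alpha'.
\]
Put $I=[-2x_0,2x_0]$ and $\Omega=[0,T]\times[-2x_0-1,2x_0+1]$. Unless
otherwise stated, constants depend only on these parameters. Below,
$\eta>0$ is small in terms of them, and $\eps\le\eta$.

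\subsection{A constraint on the initial data}

We say that $u^\eps$ has property $(P_\eta)$ if
\[
 \big||u^\eps(t,x)|-1\big|\le\eta,\qquad
 |u^\eps(t',x')-e^{i(t'-t)/\eps}u^\eps(t,x)|\le\eta
\]
whenever $x\in I$, $t,t'\in[0,T]$, $|t-t'|\le\eps$ and $|x-x'|\le\eps$. For
fixed $\eps$, this is a closed condition on $u^\eps(0)\in H^1$.

Put $U(s,y)=u^\eps(\eps s,\eps y)$, which solves \eqref{eq:foc} with
$\eps=1$. Fix a smooth $\chi\ge0$ with integral $1$, supported in
$|y|\le1/100$, and let $U_\chi=\chi*_yU$.

\begin{lemma}\label{lem:P}
There is an absolute constant $C_1\ge1$ with the following property.
Suppose that $||a|-1|+|v|\le\eta/C_1$ on $\Omega$. If the quantity under
the $\limsup$ in \eqref{eq:fail1} or in \eqref{eq:fail2} is at most
$\eta/C_1$, and $\eps$ is small (depending on $a$ and $\phi_1$), then
$(P_\eta)$ holds.
\end{lemma}

\begin{proof}
Put $\eta_0=\eta/C_1$. For \eqref{eq:fail2}, use $\d_x\phi=\O(\eta_0)$,
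$\d_t\phi=1+\O(\eta_0)$, and the uniform continuity of $ae^{i\phi_1}$ on
$\Omega$. For \eqref{eq:fail1}, we have $|U|=1+\O(\eta_0)$ and
$\d_y\arg U=j^\eps/|U|^2=\O(\eta_0)$. Hence
$U(s,y')=U_\chi(s,y)+\O(\eta_0)$ for $\eps y\in I$ and $|y'-y|\le1$. Since
$\int\chi''=0$,
\[
 i\d_sU_\chi=-\tfrac12\chi''*U-\chi*(|U|^2U)=-U_\chi+\O(\eta_0).
\]
It remains to integrate this over a time at most $1$.
\end{proof}

\begin{lemma}\label{lem:riccati}
Let $u^\eps$ be a smooth solution with property $(P_\eta)$. Write
$u^\eps(0)=Re^{iS/\eps}$ with $R>0$, and put $V=S'$. There is a function
$m(x,\lambda)$ on $I\times\DD$, smooth in $x$ and holomorphic in
$\lambda$, such that
\begin{equation}\label{eq:riccati}
 m=m_+(\lambda)+\O(\eta),\qquad
 \eps\d_xm=i(2\lambda+V)m-R(1+m^2)+\mathsf e,
\end{equation}
with $\mathsf e=\O(\tau')$. If $u^\eps$ is periodic in $x$, so is $m$.
\end{lemma}

\begin{proof}
The Zakharov--Shabat matrices
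\[
 \mathcal X=\begin{pmatrix}-i\lambda&U\\-\bar U&i\lambda\end{pmatrix},
 \qquad\mathcal T=\mathcal T_0+\d_y\mathcal T_1,
\]
where
\[
 \mathcal T_0=\lambda\mathcal X+\tfrac i2|U|^2\diag(1,-1),\qquad
 \mathcal T_1=\frac i2\begin{pmatrix}0&U\\\bar U&0\end{pmatrix},
\]
satisfy $\d_s\mathcal X-\d_y\mathcal T+[\mathcal X,\mathcal T]=0$.

\smallbreak\noindent{\bf First step: one unit of time.}
Consider smooth solutions with $|U|\le2$ on $[j,j+1]\times[y-1,y+1]$. We
claim that the propagator of $\d_s\Psi=\mathcal T(s,y)\Psi$, from $j+1$ to
$j$, is a Lipschitz function of $U$ for the sup norm on this box. The
point is that $\mathcal T$ contains $\d_yU$.

Extend $\Psi$ to the box as a common solution of
$\d_s\Psi=\mathcal T\Psi$ and $\d_y\Psi=\mathcal X\Psi$. Then
$\Psi(s,y+z)=Y(s,z)\Psi(s,y)$, where $\d_zY=\mathcal XY$ and
$Y(s,0)={\rm Id}$. The matrix $B(s)=\int\chi(z)Y(s,z)dz$ is within $1/2$
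of the identity. Integrating by parts, we find that
$\Phi(s)=B(s)\Psi(s,y)$ solves
\[
 \dot\Phi=\Big(\int\big(\chi\mathcal T_0-\chi'\mathcal T_1
 -\chi\mathcal T_1\mathcal X\big)Y\,dz\Big)B^{-1}\Phi .
\]
This coefficient, $B$ and $B^{-1}$ are bounded and Lipschitz functions of
$U\in L^\infty$. Gronwall's lemma proves the claim.

If $U=e^{i(s+\theta)}$, with $\theta$ a real constant, then
$Z=\diag(1,U)\Psi$ solves
\[
 \d_sZ=\big(\tfrac i2+\lambda\mathcal X_*\big)Z,\qquad
 \mathcal X_*=\begin{pmatrix}-i\lambda&1\\-1&i\lambda\end{pmatrix},\qquad
 \mathcal X_*\binom1{m_\pm}=\pm i\kappa\binom1{m_\pm}.
\]

\smallbreak\noindent{\bf Second step: backward growth.}
Let $n=\lfloor T/\eps\rfloor$. For each $y$ separately, solve
$\d_s\Psi=\mathcal T\Psi$ with
$\Psi(n,y)=(1,m_+\overline{U_\chi(n,y)})$. This solution is holomorphic in
$\lambda$, and it is periodic in $y$ if $U$ is. For $\eps y\in I$ and
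$0\le j\le n$, write
\[
 \diag(1,U(j,y))\Psi(j,y)=z_j^+(1,m_+)+z_j^-(1,m_-).
\]
By $(P_\eta)$ and the first step, $z_n^+=1+\O(\eta)$, $z_n^-=\O(\eta)$,
and
\[
 z_j^\pm=e^{-i/2}e^{\mp i\lambda\kappa}z_{j+1}^\pm
 +\O(\eta)\big(|z_{j+1}^+|+|z_{j+1}^-|\big).
\]
Since $\IM(\lambda\kappa)>\alpha'/(2T)$, the cone $|z^-|\le C\eta|z^+|$ is
preserved for $C$ large and $\eta$ small. In this cone,
$|z_j^+|\ge(e^{\IM(\lambda\kappa)}-\O(\eta))|z_{j+1}^+|$. For $\eta$ small
we conclude that $|\Psi_1(0,y)|^2\ge c/\tau'$, and that
\[
 m(x,\lambda):=e^{iS(x)/\eps}\frac{\Psi_2}{\Psi_1}(0,x/\eps)
 =m_+(\lambda)+\O(\eta).
\]

\smallbreak\noindent{\bf Third step: the defect.}
By the compatibility relation, $\d_y\Psi-\mathcal X\Psi$ solves the same
equation in $s$ as $\Psi$. Since $\mathcal T$ is trace free,
$\det(\Psi,\d_y\Psi-\mathcal X\Psi)$ does not depend on $s$. At $s=n$ it
is $\O(1)$, because $\d_yU_\chi=\chi'*U$ is bounded. At $s=0$ it equals
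\[
 \Psi_1^2\,e^{-iS/\eps}\big(\eps\d_xm-i(2\lambda+V)m+R(1+m^2)\big).
\]
Hence $\mathsf e=\O(\tau')$.
\end{proof}

Next we compare two solutions of \eqref{eq:riccati}. A tilde denotes a
difference, as in $\tilde m=m_2-m_1$.

\begin{lemma}\label{lem:two}
For $j=1,2$, let $m_j$ be holomorphic in $\lambda$ and satisfy
\eqref{eq:riccati} on $I\times\DD$, with $R_j=1+\O(\eta)$, $V_j=\O(\eta)$
and errors $\mathsf e_j$. Suppose that
\[
 N(x):=|\tilde R|+|\tilde V|+\sup_{\DD}(|\mathsf e_1|+|\mathsf e_2|)
 \le\varrho\quad\text{on }I,\qquad\tau'\le\varrho\le1 .
\]
Then $|\tilde m|\le C\varrho^{3/4}$ for $|x|\le x_0$ and $\lambda$ in a
fixed neighborhood of $\lambda_0$. If in addition $N=\O(\tau')$ for
$|x|\ge x_0$, then
$|\tilde m(\pm x_0,\lambda_0)|\le C(\varrho\tau')^\vartheta$.
\end{lemma}

\begin{proof}
We have $|\tilde m|\le1$ and $\eps\d_x\tilde m=\mathsf q\tilde m+\O(N)$,
where
\[
 \mathsf q=i(2\lambda+V_1)-R_1(m_1+m_2)=-2i\kappa+\O(\eta).
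\]
Thus $\pm\RE\mathsf q\ge c_0$ on $\Gamma_\pm$. Integrating from
$\pm2x_0$, we get for $|x|\le x_0$
\[
 |\tilde m(x,\cdot)|\le\tau'+C\sup_{[x,2x_0]}N\ \text{ on }\Gamma_+,\qquad
 |\tilde m(x,\cdot)|\le\tau'+C\sup_{[-2x_0,x]}N\ \text{ on }\Gamma_-.
\]
The function $\log|\tilde m(x,\cdot)|$ is subharmonic and nonpositive.
Each arc has harmonic measure $\vartheta$ at $\lambda_0$, and their union
has harmonic measure at least $3/4$ near $\lambda_0$. Both bounds follow.
\end{proof}

Suppose that $m_1$ and $m_2$ in Lemma~\ref{lem:two} both come from
Lemma~\ref{lem:riccati}. Fix $\lambda$ near $\lambda_0$, and let $K$ solve
\[
 \eps K'=-\mathsf pK,\qquad \mathsf p=i(2\lambda+V_1)-2R_1m_1 .
\]
Subtracting the two Riccati equations gives, for $|x|\le x_0$,
\begin{equation}\label{eq:key}
 \eps\d_x(K\tilde m)
 =K\big(im_1\tilde V-(1+m_1^2)\tilde R+\O(\varrho^{3/2}+\tau')\big).
\end{equation}

\subsection{The periodic case}

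\begin{proof}[Proof of Theorem~\ref{th:sharp} for $\E=\T$]
{\bf First step: global solutions of the limit system.}
For real $a$, put $r=v-2i(a-1)$. The equations for $(v,a)$ are equivalent
to
\begin{equation}\label{eq:r}
 \d_tr=i\d_xr-\tfrac14(3r+\bar r)\d_xr .
\end{equation}
For $r=\sum_kr_k(t)e^{ikx}$, with $r_k$ continuous on $[0,\infty)$, let
\[
 r_k^*=\sup_{t\ge0}e^{t/2}\max(|r_k(t)|,|r_{-k}(t)|),\qquad
 \|r\|_*=\sum_k(1+|k|)^2e^{w_0|k|}r_k^* .
\]
Let $F_k$ be the Fourier coefficients of $-\frac14(3r+\bar r)\d_xr'$, and
define $\mathcal B(r,r')$ by
\[
 \mathcal B_k(t)=\int_0^te^{-k(t-t')}F_k(t')dt'\quad(k\ge1),\qquad
 \mathcal B_k(t)=-\int_t^\infty e^{-k(t-t')}F_k(t')dt'\quad(k\le0).
\]
Then $\mathcal B_k^*\le4(1+|k|)^{-1}\sum_lr_{k-l}^*|l|(r')_l^*$. Since
$|l|/(1+|k|)\le\min(|l|,1+|k-l|)$, Young's inequality gives, for $p=1,2$,
\begin{equation}\label{eq:B}
\begin{gathered}
 \|\mathcal B(r,r')\|_*\le C\|r\|_*\|r'\|_*,\\
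 \|\mathcal B(r,r')^*\|_{\ell^p}\le C\min\big(\|r^*\|_{\ell^p}\|r'\|_*,\
 \|r\|_*\|(r')^*\|_{\ell^p}\big).
\end{gathered}
\end{equation}

Consider the Banach space of functions $\psi=\sum_{k\ge1}\psi_ke^{ikx}$,
with norm $\sum(1+k)^2e^{w_0k}|\psi_k|$. Let $\mathcal U$ be its open ball
of radius $c\eta$, with $c$ small. For $\psi\in\mathcal U$, the equation
\[
 r=\sum_{k\ge1}e^{-kt}\psi_ke^{ikx}+\mathcal B(r,r)
\]
is solved by contraction. Its solution satisfies \eqref{eq:r} and
$\|r\|_*\le4c\eta$, and it depends continuously on $\psi$. By
\eqref{eq:B}, two such solutions satisfy
\begin{equation}\label{eq:graph}
 \|\tilde r(0)-\tilde\psi\|_{L^2}\le C\eta\|\tilde\psi\|_{L^2},\qquad
 \|\tilde r(0)\|_{L^\infty}\le C\sum_k|\tilde\psi_k| .
\end{equation}

Set $v=\RE r$ and $a=1-\frac12\IM r>0$. The mean of $v$ is conserved and
tends to $0$, so it vanishes. Therefore $\phi_0(x)=\int_0^xv(0,\cdot)$ is
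periodic. With $\phi=\phi_0+\int_0^t(a^2-v^2/2)$, we obtain a solution of
the limit system in $C([0,\infty),\H_{w_0}^3\times\H_{w_0}^2)$, and
$(v,a-1)=\O(e^{-t/2})$. Its speeds are $\omega v$ and $\omega v\pm ia$, so
$\Lambda\le1+\O(\eta)\le1+\delta$. For $c$ small,
$|a-1|+|v|\le\eta/C_1$.

\smallbreak\noindent{\bf Second step: Baire's argument.}
Let $\mathcal F_n$ be the set of $\psi\in\mathcal U$ such that the
solution with data $a(0)e^{i\phi_0/\eps}$ has property $(P_\eta)$ for all
$\eps\le1/n$. This set is closed in $\mathcal U$. By Lemma~\ref{lem:P},
any $\psi\notin\bigcup_n\mathcal F_n$ satisfies \eqref{eq:fail1} and
\eqref{eq:fail2}. It thus suffices to show that $\mathcal F_n$ has empty
interior.

Suppose that $\psi^1$ is an interior point. For small $\eps$,
Lemma~\ref{lem:riccati} provides a periodic $m_1$. The mean in $x$ of
$\mathsf p$ is holomorphic in $\lambda$, and it equals
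$-2i\kappa(\lambda)+\O(\eta)$. By Rouch\'e's theorem, this mean takes the
value $-i\eps\lfloor\xi/\eps\rfloor$ at some $\lambda=\lambda_0+\O(\eta)$.
For this $\lambda$ the function $K$ is periodic. We normalize it by
$\|K\|_{L^2(\T)}=1$.

Let $\Pi$ be the projection on the frequencies $k$ with
$|\eps k-\xi|\le(w_1/w_0-1)\xi$. These are positive, since $w_1<2w_0$, and
they satisfy $w_0k\le w_1\xi/\eps$. From $\eps K'=(i\xi+\O(\eta))K$ and
Parseval's identity we get $\|K-\Pi K\|_{L^2}=\O(\eta)$. As
$\int(\Pi K)^2=0$, it follows that $\int K^2=\O(\eta)$.

Put $\psi^2=\psi^1+\tau\Pi K$. The norm of the perturbation is
$\O(\eps^{-3}e^{(w_1\xi-\alpha)/\eps})$, which tends to $0$. So
$\psi^2\in\mathcal F_n$ for small $\eps$, and Lemma~\ref{lem:riccati}
provides $m_2$. By \eqref{eq:graph}, Lemma~\ref{lem:two} applies with
$\varrho=C\eps^{-1/2}\tau$, and $\tilde r(0)=\tau K+\O(\eta\tau)$ in $L^2$.
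Integrating \eqref{eq:key} over a period gives
\[
 \int_\T K\big(im_1\tilde V-(1+m_1^2)\tilde R\big)dx=o(\tau).
\]
On the other hand, $m_1=m_+(\lambda_0)+\O(\eta)$, and
\[
 \tilde V-2i\nu\tilde R
 =\frac{1+\nu}2\,\tilde r(0)+\frac{1-\nu}2\,\overline{\tilde r(0)} .
\]
The same integral is therefore equal to
\[
 im_+(\lambda_0)\int_\T K(\tilde V-2i\nu\tilde R)\,dx+\O(\eta\tau)
 =im_+(\lambda_0)\frac{1-\nu}2\,\tau+\O(\eta\tau).
\]
Since $\nu<1$, this is a contradiction for $\eta$ small.
\end{proof}

\begin{remark}
The factor $1-\nu$ reflects the mechanism. At frequency $\xi/\eps$, a mode
that decays for the limit system has a nonzero component on the growing
mode of \eqref{eq:foc}.
\end{remark}

\subsection{The case of the line}

\begin{proof}[Proof of Theorem~\ref{th:sharp} for $\E=\R$]
{\bf First step: the limit solutions.}
By \cite[Theorem~1.1]{CG1}, the limit system with data $(0,e^{-x^2})$ has
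a solution $(\phi^\flat,a^\flat)\in C([0,t_*],\H_1^3\times\H_1^2)$, for
some $t_*>0$. Then
$(\phi,A)(t,x)=(L\phi^\flat,a^\flat)(t/L,x/L)$ is also a solution. For $L$
large it is defined on $[0,T_1]$, and for $|\IM z|\le w_1$,
\[
 |v|+|\rho-e^{-2z^2/L^2}|\le C(T_1)/L .
\]
Fix $L$ so large that $\Lambda\le1+\delta$, that $T_1|v|\le(w_1-w_0)/2$ in
this strip, and that $||A|-1|+|v|\le\eta/C_1$ on $\Omega$.

Let $\mathcal U$ be the real Banach space of bounded holomorphic functions
on $|\IM z|<w_1$ that are real on $\R$. For $\theta\in\mathcal U$, solve
$\d_t\Theta+v\d_x\Theta=0$, $\Theta(0)=\theta$, along complex
characteristics. Then $\Theta$ is bounded and holomorphic for
$|\IM z|<(w_0+w_1)/2$. Hence $(\phi,Ae^{i\Theta})$ solves the limit system
and satisfies (1). Its data are $\phi_0=0$ and $a_0=Re^{i\theta}$, with
$R=e^{-x^2/L^2}$. In Lemma~\ref{lem:riccati} they correspond to
$V=\eps\theta'$.

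\smallbreak\noindent{\bf Second step: Baire's argument.}
Define the closed sets $\mathcal F_n\subset\mathcal U$ as before, and
suppose that $\theta_1$ is an interior point of $\mathcal F_n$. Let $m_1$
be given by Lemma~\ref{lem:riccati}. For small $\eps$ we have
$|V_1|\le\eta$. In the estimates as $\eps\to0$ below, constants may depend
on $\theta_1$.

The function $i(\lambda+\sqrt{\lambda^2+R^2})/R$ satisfies
\eqref{eq:riccati} for $(R,V_1)$, with an error $\O(\eps)$. By
Lemma~\ref{lem:two}, it differs from $m_1$ by $\O(\eps^{3/4})$ for
$\lambda=\lambda_0$ and $|x|\le x_0$. We now fix $\lambda=\lambda_0$. Then
$\mathsf p=-2i\sqrt{R^2-\nu^2}+\O(\eps^{3/4})$, where the square root is
real and equals $\xi/2+\O(x^2)$. Normalize $K$ by $K(0)=1$. We obtain
\begin{equation}\label{eq:K}
 |K(x)|\le e^{C\eps^{-1/4}|x|},\qquad
 (Km_1)(\sqrt\eps z)\,e^{-i\xi z/\sqrt\eps}\to m_+(\lambda_0)
 \quad\text{for each }z\in\R .
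\end{equation}

Put $\theta_2=\theta_1+\tau e^{-b_0x^2/\eps}\sin(\xi x/\eps)$. The
perturbation has norm at most $e^{(b_0w_1^2+w_1\xi-\alpha)/\eps}$, so
$\theta_2\in\mathcal F_n$ for small $\eps$. Here $\tilde R=0$ and
\[
 \tilde V=\tau e^{-b_0x^2/\eps}
 \big(\xi\cos(\xi x/\eps)-2b_0x\sin(\xi x/\eps)\big).
\]
Both parts of Lemma~\ref{lem:two} apply, with $\varrho=C\tau$. Integrating
\eqref{eq:key} gives
\[
 \Big|\int_{-x_0}^{x_0}Km_1\tilde V\,dx\Big|
 \le Ce^{C\eps^{-1/4}}\big((\tau\tau')^\vartheta+\tau^{3/2}+\tau'\big)
 =o(\tau\sqrt\eps).
\]
Now set $x=\sqrt\eps z$ in the integral. By \eqref{eq:K}, dominated
convergence and the Riemann--Lebesgue lemma,
\[
 \frac1{\tau\sqrt\eps}\int_{-x_0}^{x_0}Km_1\tilde V\,dx
 \longrightarrow\frac\xi2\,m_+(\lambda_0)\sqrt{\pi/b_0}\ne0 .
\]
This contradiction shows that each $\mathcal F_n$ has empty interior.
Baire's theorem and Lemma~\ref{lem:P} complete the proof.
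\end{proof}

\end{document}
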